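# Brown measure convergence for all polynomials in random permutation and Gaussian matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the eigenvalue distribution of every matrix-valued ∗-polynomial in independent uniform permutation matrices and GUE matrices converges in probability to the Brown measure of its free limit. In particular, every non-Hermitian weighted adjacency matrix of a random lift of a finite graph has a limiting spectral law. The main step is a polynomial lower bound on the least singular value. It rests on a rigidity theorem: outside a periodic case, the values of a solution of a linear system on a random graph cannot concentrate on an algebraic variety.

## 1. Introduction

Let $U_1,\dots,U_d$ be uniform $N\times N$ permutation matrices and let $H_1,\dots,H_{d'}$ be GUE matrices with entries of variance $1/N$, all independent. We allow $d'=0$. Nica [Ni] proved that the $U_i$ are asymptotically free. Neagu [Ne] proved that the ∗-moments of $(U,H)$ converge, in mean and almost surely, to those of a free family $(u,s)$ of Haar unitaries and semicirculars. This determines the limiting eigenvalue distribution of self-adjoint polynomials. For non-normal polynomials, convergence of ∗-moments does not control the eigenvalues. We treat all polynomials.

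A *polynomial* is an $r\times r$ matrix $a$ whose entries are complex noncommutative polynomials in the $U_i$, $U_i^{-1}$ and $H_j$. This covers Ginibre matrices, their adjoints, and square Wishart matrices. Put $A_N=a(U,H)$. The *Brown measure* $\mu_a$ is the probability measure on $\mathbb C$ with
$$\int\log|\zeta-z|\,d\mu_a(\zeta)=\tau\log|a(u,s)-z|,$$
where $\tau$ is the normalized trace.

**Theorem 1.** *For every polynomial $a$, the empirical eigenvalue distribution of $A_N$ converges weakly in probability to $\mu_a$.*

A *marked tuple* $P$ is a $d$-tuple of permutation matrices, of any common size, in which one nonzero entry of one matrix has been multiplied by a number of modulus one. Let $\mathcal N_a$ be the union of the spectra of $a(P,0)$ over all marked tuples. It is a countable union of semialgebraic sets of real dimension at most one, so it has Lebesgue measure zero.

**Theorem 2.** *Let $z\notin\mathcal N_a$.*

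*(a) There is $C=C(a,z)$ such that $\mathbb P\big(s_{\min}(A_N-z)\ge N^{-C}\big)\to1$.*

*(b) $\frac1{rN}\log|\det(A_N-z)|\to\tau\log|a(u,s)-z|$ in probability.*

Theorem 1 applies to any complex-weighted adjacency matrix of a random $N$-lift of a fixed finite directed graph, and to the non-backtracking matrix of a random lift of any finite graph. It also turns the two examples of [Ne] into statements about eigenvalues. A GUE matrix with randomly permuted rows obeys the circular law, and a square Wishart matrix with randomly permuted rows has the eigenvalue law of its R-diagonal limit.

### Previous results

*Permutations.* Bordenave and Collins [BC] proved strong asymptotic freeness, which controls norms but not the distribution of complex eigenvalues. Basak, Cook and Zeitouni [BCZ] proved the circular law for $U_1+\dots+U_d$ when $d$ grows with $N$. At fixed degree, the best result is that of He and Huang [HH], building on [AD]. They proved the oriented Kesten–McKay law conjectured in [BCh] for the adjacency matrix of a uniform regular digraph, with the bound $s_{\min}\ge e^{-o(N)}$ at Gaussian rational shifts. Their proof uses arithmetic determinant bounds and finite fields. The permutation analogue of their law is the case $a=U_1+\dots+U_d$ of Theorem 1.

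*Entries with densities.* Brown measure convergence was proved for quadratic polynomials in Ginibre matrices in [CGH], and for all Ginibre polynomials without adjoints by Han [H1]. Collins, Kitagawa, Miyagawa, Yuan and Zhong [CKMYZ] proved it, almost surely, for all GUE polynomials. Han [H2] extended it to Wigner and i.i.d. matrices with bounded densities.

*What is new.* To my knowledge, Theorem 1 is the first such result for arbitrary polynomials in a discrete ensemble, and the first for arbitrary mixtures of permutations and Gaussians. The bound in Theorem 2(a) is polynomial and needs no arithmetic assumption on the coefficients. We do not obtain rates or almost sure convergence.

### Method and conventions

We linearize and factor $A_N-z$ into irreducible pieces (§2). Periodic pieces are inverted directly (§3). For the other pieces that involve only permutations, we prove the rigidity theorem (§§4–5) and apply it to the Green's function. It shows that a random double switching greatly increases the determinant of a nearly singular matrix. Since switching is reversible, such matrices are rare (§6). Pieces with a Gaussian variable are treated in §7, and §8 deduces Theorem 1.

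Several ideas come from earlier work. The entropy count is that of Bowen [Bo] and of Backhausz and Szegedy [BS], who also combined it with the heat flow. Reversed transpositions, and entropy as a way to exclude atoms, appear in [HH]. The combination of logarithmic derivatives and nets in §7 appears in [H2]. Section 8 uses the polynomial method of [CGTV].

We assume $d\ge2$, adding unused variables if necessary. Constants $c,C$ do not depend on $N$, and "whp" means with probability tending to one. Except in §8, we discard the event that some $\|H_j\|>3$. Let $\lambda$ be the regular representation of the free group $F_d$. We use two results about it.

* [BC] For $f\in M_r(\mathbb C[F_d])$, the norm of $f(U)$ on $\mathbb C^r\otimes\mathbf 1^\perp$ converges in probability to $\|\lambda(f)\|$.
* [Ha] If $f\in\mathbb C[F_d]$ is supported on words of length $\ell$, then $\|\lambda(f)\|\le(\ell+1)\|f\|_2$.

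## 2. Reduction to stable networks

Write $x=(x_i)$ for the list $(U,H)$. A *network* $M$ consists of finite-dimensional complex spaces $V$ and $E=\bigoplus_iE_i$, with one summand for each variable, and linear maps $p=(p_i),\,q=(q_i):V\to E$. Its operator is
$$D=D_M(x):V\otimes\mathbb C^N\to E\otimes\mathbb C^N,\qquad (Dv)_i=(p_i\otimes I-q_i\otimes x_i)v.$$
A *port* is a pair $h=(i,\pm)$, and $\bar h=(i,\mp)$ is its opposite. Put $\pi_{(i,+)}=p_i$ and $\pi_{(i,-)}=q_i$.

A *subnetwork* consists of subspaces $V'\subset V$ and $E_i'\subset E_i$ with $p_iV'+q_iV'\subset E_i'$. Put $\chi(M)=\dim V-\dim E$. Call $M$ *semistable* if $\chi(M)=0$ and all subnetworks have $\chi\le0$. Call it *stable* if, in addition, $M\neq0$ and all proper nonzero subnetworks have $\chi<0$.

Networks are representations of a quiver. The semistable ones form an abelian category whose simple objects are the stable ones [K]. Schur's lemma therefore gives:

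**(S)** If $M_1,M_2$ are stable and non-isomorphic, every subnetwork of $(M_1\otimes\mathbb C^{k})\oplus (M_2\otimes\mathbb C^{l})$ with $\chi=0$ has the form $(M_1\otimes L_1)\oplus(M_2\otimes L_2)$ for subspaces $L_1,L_2$.

Call $M$ *nonsingular* if $D_M(P,0)$ is invertible for every marked tuple $P$. Such an $M$ is semistable. Also $D_M(U,H)$ is almost surely invertible, since its determinant is a nonzero polynomial in $H$.

**Proposition 3.** *If $M$ is stable and nonsingular, then $\|D^{-1}\|\le N^C$ whp.*

*Proof of Theorem 2(a) from Proposition 3.* Write $a-z=\sum_wb_ww$, where $w$ ranges over a finite set of words closed under deleting the first letter. Introduce unknowns $v_w\in\mathbb C^r\otimes\mathbb C^N$. For $w=x_iw'$, put the row $v_w-x_iv_{w'}$ in $E_i$. For $w=x_i^{-1}w'$, put the row $v_{w'}-x_iv_w$ in $E_i$. Finally, put the row $\sum b_wv_w$ in $E_1$.

This defines a network with $\chi=0$. The equation $Dv=(0,f)$ says that $v_w=w(x)v_\emptyset$ and $(a(x)-z)v_\emptyset=f$. Thus the network is nonsingular, and $\|(A_N-z)^{-1}\|\le\|D^{-1}\|$. A Jordan–Hölder filtration makes $D$ block triangular, in bases of $V$ and $E$ that do not depend on $N$. The diagonal blocks come from stable nonsingular networks, and the other blocks are bounded. Apply Proposition 3 to each diagonal block. ∎

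We now prepare the proof of Proposition 3. Suppose some $\pi_h$ is not onto $E_i$. Replace $E_i$ by a hyperplane $E_i'$ containing its image, and $V$ by $\pi_{\bar h}^{-1}E_i'$. This proper subnetwork has $\chi\ge0$, so it is zero. Hence $\dim V=1$ and $\pi_h=0$. By nonsingularity, $D$ is then a fixed nonzero multiple of a unitary, and we are done. So assume that **every $\pi_h$ is onto**.

King's theorem [K, §6] states that a stable network admits Hermitian inner products on $V$ and the $E_i$ such that
$$\sum_h\pi_h^*\pi_h=I_V,\qquad \Gamma_h+\Gamma_{\bar h}=I_{E_i},\qquad\text{where }\Gamma_h=\pi_h\pi_h^*. \tag{1}$$
Call a network *balanced* if (1) holds and all $\pi_h$ are onto. Then $\chi=0$, by taking traces, and $0<\Gamma_h<I$. Consequently
$$\sum_{h'\ne h}|\pi_{h'}v|^2\ge c|v|^2\qquad\text{for every port }h. \tag{2}$$

**The dual network.** Let $M^\dagger$ have edge spaces $E_i^*$ and
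$$V^\dagger=\{(u,u')\in E^*\oplus E^*:\ p^\top u=q^\top u'\}.$$
Its maps $(p_i^\dagger,q_i^\dagger)$ are $(u_i,u_i')$ for permutation variables and $(u_i',u_i)$ for Gaussian variables. Put $D^\dagger=D_{M^\dagger}(U,H^\top)$. Up to a unitary factor, $D^\dagger(u,u')=u'-x^\top u$, whereas $D^\top u=p^\top u-q^\top x^\top u$.

The dual is stable. Indeed, let $n=\dim V$, let $E'=\bigoplus E_i'\subset E$, and let $V'=p^{-1}E'\cap q^{-1}E'$. Since $V^\dagger$ is the annihilator of $\{(pv,-qv)\}$, the largest subnetwork of $M^\dagger$ with edge space $E'^\perp$ has vertex dimension $n-2\dim E'+\dim V'$. Its value of $\chi$ is therefore $\dim V'-\dim E'$.

The port maps of $M^\dagger$ are onto, by the argument above and by inspection when $n=1$. The dual is nonsingular because $\ker D_{M^\dagger}(\bar P,0)\cong\ker D_M(P,0)^\top$.

Given $u\in E^*\otimes\mathbb C^N$, let $\tilde u$ be the orthogonal projection of $(u,x^\top u)$ on $V^\dagger\otimes\mathbb C^N$. Then
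$$\|\tilde u-(u,x^\top u)\|+\|D^\dagger\tilde u\|\le C\|D^\top u\|. \tag{3}$$
In particular, $\|D^{-1}\|\le C(1+\|(D^\dagger)^{-1}\|)$.

## 3. The periodic case

**In §§3–6, networks have $E_j=0$ for every Gaussian variable.** Write $(U_iv)(y)=v(\sigma_iy)$. Form the graph on $[N]$ with an edge $(y,i)$ from $y$ to $\sigma_iy$. This edge occupies port $(i,+)$ at $y$ and port $(i,-)$ at $\sigma_iy$, and
$$Dv(y,i)=p_iv(y)-q_iv(\sigma_iy).$$

An *itinerary* is a sequence of pairs of distinct ports $(h_j,h_j')$ with $h_{j+1}=\overline{h_j'}$. A *strand* along it is a sequence $v_j\in V$, not all zero, such that
$$\pi_hv_j=0\quad(h\ne h_j,h_j'),\qquad \pi_{h_j'}v_j=\pi_{h_{j+1}}v_{j+1}. \tag{4}$$
By (2), a solution of (4) that vanishes at one index vanishes everywhere. Call a balanced network *branching* if its strands have bounded length.

**Lemma 4.** *If $M$ is balanced, stable, nonsingular and not branching, then $\|D^{-1}\|\le C$ for all permutations.*

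*Proof.* For a bi-infinite itinerary $\omega$, let $S_k(\omega)$ be the space of values $v_0$ of solutions of (4) on $[-k,k]$. These spaces decrease to the space $S(\omega)$ of values $v_0$ of bi-infinite solutions. The set of $\omega$ with $S(\omega)\ne0$ is closed and shift invariant, and it is nonempty by compactness. So it contains a recurrent point $\omega$.

Choose $k$ with $S_k(\omega)=S(\omega)$, and $\ell\ge1$ such that the shift of $\omega$ by $\ell$ agrees with $\omega$ on $[-k,k]$. Then $v_0\mapsto v_\ell$ is an injective endomorphism of $S(\omega)$. After reindexing, an eigenvector gives a strand with $h_{\ell+1}=h_1$ and $v_{\ell+1}=\zeta v_1$, where $\zeta\ne0$.

Suppose $|\zeta|=1$. The closed itinerary defines partial permutations of $[\ell]$. Complete them to permutations, and multiply the entry of the closing edge by $\zeta^{\pm1}$. The added edges occupy only ports on which the $v_j$ vanish. So $(v_1,\dots,v_\ell)\in\ker D_M(P,0)$ for a marked tuple $P$, a contradiction.

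Thus $|\zeta|\ne1$. Let $M_0$ be the network with vertex basis $e_1,\dots,e_\ell$ and edge basis $f_1,\dots,f_\ell$, where
$$\pi_{h_j'}e_j=f_j,\qquad \pi_{h_{j+1}}e_{j+1}=f_j\ \ (j<\ell),\qquad \pi_{h_1}e_1=\zeta^{-1}f_\ell,$$
and all other ports vanish. Up to a unitary factor, $D_{M_0}=I-W$, where $W$ is a cyclic block shift and $\zeta W^\ell$ is unitary. So $D_{M_0}$ has a uniformly bounded inverse, and $M_0$ is semistable.

The morphism $e_j\mapsto v_j$, $f_j\mapsto\pi_{h_j'}v_j$ has a nonzero image with $\chi\ge0$, so it is onto $M$. To solve $D_Mv=f$, lift $f$ to $M_0$, solve there, and map back. ∎

By Lemma 4 and (3), we may assume that both $M$ and $M^\dagger$ are branching.

## 4. Typical graphs and spreading

The *type* of a labelling of the edges by a finite alphabet is the empirical law $\nu$ of the $2d$ labels seen at the ports of a vertex. Let $\nu_i$ be its marginal at the ports $(i,\pm)$, and let $\operatorname{Ent}$ denote Shannon entropy. Call a sequence of graphs with $N\to\infty$ *typical* if it has the following properties.

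* **(G1)** For each $R$, all but $o(N)$ of the balls of radius $R$ are trees.
* **(G2)** For each $\delta>0$ there is $\varepsilon>0$ such that, for large $N$, every set of $t\le\varepsilon N$ vertices spans at most $(1+\delta)t$ edges.
* **(G3)** $\limsup\|f(U)|_{\mathbf 1^\perp}\|\le\|\lambda(f)\|$ for all $f\in\mathbb C[F_d]$.
* **(G4)** For each finite alphabet, uniformly in $\nu$, the number of labellings of type $\nu$ is at most $\exp\big(N[\operatorname{Ent}\nu-\sum_i\operatorname{Ent}\nu_i]+o(N)\big)$.

Each property holds in probability. (G1) is standard, and (G3) is [BC]. For (G2), the failure probability is at most $\sum_{1\le t\le\varepsilon N}\binom Nt2^{dt}(t/N)^{(1+\delta)t}$, which tends to zero for small $\varepsilon$.

For (G4), there are at most $e^{N\operatorname{Ent}\nu}$ ways to label the ports with type $\nu$. The permutation $\sigma_i$ matches the labels with probability $\prod_b(N\nu_i(b))!/N!=e^{-N\operatorname{Ent}\nu_i+O(\log N)}$. There are polynomially many types, so Markov's inequality applies.

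A diagonal argument now gives sets $\Omega_N$ of graphs, with $\mathbb P(\Omega_N)\to1$, such that every sequence chosen from them is typical.

**Lemma 5.** *Let $M$ be balanced and branching, and fix a typical sequence. There are $\varepsilon>0$ and $\kappa=\kappa(M)>0$, and for each $k$ constants $C,R$, such that the following holds for large $N$. Suppose $|v|\le1$ outside at most $\varepsilon N$ vertices, and $|Dv|\le1$ outside $k$ edges, called defects. Then*
$$\#\{y:|v(y)|>s\}\le CNs^{-1/\kappa}+C\qquad(s\ge1).$$
*If the $R$-neighbourhoods of the defects are disjoint trees, then $\max|v|\le CN^\kappa$.*

*Proof.* Let $L$ exceed every strand length, let $B$ bound the size of a ball of radius $L$, and let $K=K(M)$ be large. For $s\ge K$, consider the graph induced on $\Lambda_s=\{|v|>s\}$. Call a vertex of $\Lambda_s$ *exposed* if it lies on a defect or has a neighbour in $\Lambda_{s/K}\setminus\Lambda_s$.

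At an unexposed vertex, each port leading out of $\Lambda_s$ has $|\pi_hv|\le2s/K$. By (2), the vertex has degree at least two in $\Lambda_s$. There is also no non-backtracking walk through $L$ unexposed vertices of degree two. Indeed, the values along it would solve (4) with errors at most $2s/K$. These finitely many linear systems are injective, so the values would be at most $C(M)s/K<s$.

Let $t=|\Lambda_s|$. Let $e$ count its exposed vertices, and $b$ its vertices of degree at least three. We have shown that $t\le B(e+b)$. By (G2) with $\delta=1/(4B)$, we have $2t+b-2e\le2(1+\delta)t$. Hence
$$t\le6Be\le A\,(|\Lambda_{s/K}|-t+k),\qquad A=12dB. \tag{5}$$
Iteration gives $|\Lambda_{K^j}|\le\theta^jN+Ak$ with $\theta=A/(A+1)$. This is the first claim, with $K^{-1/\kappa}=\theta$.

Once $\theta^jN<1$, the sets $\Lambda_{K^j}$ have at most $Ak+1$ elements. So there is $s\le CN^\kappa$ with $\Lambda_s=\Lambda_{s/K}$ and $|\Lambda_s|\le Ak+1$. At each vertex of $\Lambda_s$, at least two ports lead into $\Lambda_s$ or lie on a defect.

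Take $R>Ak+2$. A component of $\Lambda_s$ that touches a defect is a tree and touches only that defect. If it has $t'$ vertices, it has at most $2(t'-1)+1$ such ports, which is too few. Thus no vertex is exposed, and (5) shows that $\Lambda_s$ is empty. ∎

## 5. Solutions avoid algebraic varieties

**Theorem 6.** *Let $M$ be balanced and branching, not necessarily stable, with $p-q$ invertible. Along a typical sequence, let $v_N:[N]\to V$ satisfy $Dv_N=0$ outside $o(N)$ edges. Suppose the empirical law of $v_N$ converges to the law of a random vector $X$ with a finite moment of some positive order. Then one of the following holds.*

1. *$X\in V'$ almost surely, for some subnetwork with $\chi=0$ and $V'\ne V$.*
2. *$\mathbb P(f(X)=0)=0$ for every nonzero complex polynomial $f$ on $V$.*

The proof defines tangent spaces for the law of $X$ and shows that they form a constant subnetwork.

### 5.1 Tangent spaces of a probability measure

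Let $Y$ be a random vector in a real Euclidean space, with a finite moment of some positive order. An *observation with precision* $S>0$ is $Y+S^{-1/2}Z$, where $Z$ is an independent standard Gaussian. Let $\hat Y$ be the posterior mean, and put
$$m_Y(S)=\mathbb E(Y-\hat Y)(Y-\hat Y)^\top,\qquad \Phi_Y(S)=2\,I(Y;Y+S^{-1/2}Z),$$
where $I(\cdot\,;\cdot)$ is mutual information. We write $t$ for the precision $tI$.

If $S\le S'$, an observation with precision $S'$ is equivalent to one with precision $S$ together with $(S'-S)^{1/2}Y+Z'$, for independent noise $Z'$. Thus $m_Y$ is decreasing and $\Phi_Y$ is increasing. Also $Y-\hat Y=-S^{-1/2}(Z-\mathbb E[Z\mid\text{observation}])$. Hence $m_Y(S)\le S^{-1}$, and the rescaled errors $e_t=\sqrt t\,(Y-\hat Y)$ at precision $tS$ have moments of every order bounded uniformly in $t$.

The identity of Guo, Shamai and Verdú [GSV] states that
$$\Phi_Y(TS)=\int_0^T\operatorname{Tr}\big(S\,m_Y(tS)\big)\,dt. \tag{6}$$
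They assume finite variance. In our setting, apply their result to the posterior law at precision $t_0S$, which has Gaussian tails, and average. Then let $t_0\to0$. To see that $\Phi_Y(t)$ is finite and tends to zero with $t$, let $\xi$ be the nearest integer point to $\sqrt tY$. Then $\Phi_Y(t)\le2\operatorname{Ent}\xi+\mathbb E|\sqrt tY-\xi|^2$, and the moment assumption gives both claims.

Fix an ultrafilter on $T\to\infty$. For bounded $g$, put
$$\operatorname{LIM}g=\lim_T\frac1{\log T}\int_1^Tg(t)\frac{dt}t .$$
This functional is invariant under dilations of $t$. By the Riesz representation theorem, there is a positive semidefinite matrix function $K_S$ such that
$$\mathbb E f(Y)K_S(Y)=\operatorname{LIM}\ \mathbb E f(Y)e_te_t^\top\qquad\text{for all }f\in L^2 .$$
On the right we may replace $f(Y)$ by its conditional expectation $f_t$ given any observation of precision at least $ct$. Indeed, $f_t\to f(Y)$ in $L^2$, as one sees by approximating $f$ by bounded continuous functions.

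**Lemma 7.**

*(a) Almost surely, the range $\mathcal T_Y(Y)$ of $K_S(Y)$ does not depend on $S$.*

*(b) If a polynomial $f$ vanishes on a closed set $\Xi$, then $df(Y)$ vanishes on $\mathcal T_Y(Y)$ almost surely on $\{Y\in\Xi\}$.*

*(c) Let $S\le S'$, and let $\Pi$ be an orthogonal projection commuting with $S$, with $\operatorname{ran}(S'-S)=\ker\Pi$. Put $\epsilon(t)=\operatorname{Tr}\Pi[m_Y(tS)-m_Y(tS')]$. If $\int_1^\infty\epsilon<\infty$, then $\mathcal T_Y(Y)$ is almost surely $\Pi$-invariant. If $\epsilon(t)=0$ for some $t$, then $\Pi Y$ and $(I-\Pi)Y$ are independent.*

*Proof.* For $S\le S'$, let $\mathcal F\subset\mathcal F'$ be the σ-fields of the observations with precisions $tS$ and $tS'$. Let $e,e'$ be the corresponding errors, multiplied by $\sqrt t$, and put $f_t=\mathbb E[f(Y)\mid\mathcal F]$.

(a) The difference $e-e'$ is $\mathcal F'$-measurable, and $\mathbb E[e'\mid\mathcal F']=0$. So $\mathbb Ef_tee^\top\ge\mathbb Ef_te'e'^\top$ for $f\ge0$, which gives $K_S\ge K_{S'}$. Dilation invariance gives $K_{cS}=K_S/c$. Any two precisions are comparable, so the ranges agree.

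(b) Let $\Xi_0$ be the intersection of $\Xi$ with a ball. Let $Y'$ be a conditionally independent sample from the posterior. Then $\mathbb P(Y\in\Xi_0,\,Y'\notin\Xi_0)\to0$. When both points lie in $\Xi_0$, we have $|df(Y)(Y-Y')|\le C|Y-Y'|^2$. Jensen's inequality and the moment bounds give
$$\mathbb E\,1_{\Xi_0}(Y)|df(Y)e|^2\le t\,\mathbb E\,1_{\Xi_0}(Y)|df(Y)(Y-Y')|^2\longrightarrow0 .$$

(c) The vector $\eta=(S'-S)^{1/2}e+Z'$ is $\mathcal F'$-measurable, so $\mathbb E[\Pi e'\eta^\top\mid\mathcal F]=0$. Also $\mathbb E|\Pi(e-e')|^2=t\epsilon(t)$. If $\epsilon$ is integrable, it follows that $\operatorname{LIM}\mathbb Ef_t\Pi e\eta^\top=0$ for bounded $f$. Thus $\Pi K_S(S'-S)^{1/2}=0$, so $K_S$ commutes with $\Pi$.

If $\epsilon(t)=0$, the same identity shows that $\operatorname{Cov}(Y\mid\mathcal F)$ commutes with $\Pi$ almost surely. This covariance is the Hessian of
$$u\mapsto\log\mathbb E\exp\big(\langle u,Y\rangle-\tfrac t2\langle Y,SY\rangle\big)$$
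at a random point whose law has full support. So this function is a sum of a function of $\Pi u$ and a function of $(I-\Pi)u$. The law of $Y$ tilted by $e^{-t\langle Y,SY\rangle/2}$ is therefore a product. Since $S$ commutes with $\Pi$, so is the law of $Y$. ∎

### 5.2 Proof of Theorem 6

Pass to a subsequence along which the values of $v_N$ around a uniform vertex converge to a process $(X_g)_{g\in F_d}$ on the tree. Each $X_g$ has the law of $X$, and every edge equation holds. In particular, $p_iX$ and $q_iX$ have the same law, which we denote by that of $Y_i$. In Steps 1–5 all spaces are regarded as real Euclidean spaces.

**Step 1: an entropy inequality.** We claim that
$$\Phi_X(t)\ge\sum_i\Phi_{Y_i}(t)\qquad(t>0). \tag{7}$$
Fix finite partitions of the $E_i$. Label the edge $(y,i)$ by the cell containing $\sqrt t\,p_iv_N(y)+Z_{y,i}$, with independent standard Gaussians $Z_{y,i}$. Let $\xi_h$ be the cell containing $\sqrt t\,\pi_hX+Z_h$, and write $\xi=(\xi_h)_h$ and $\xi_i=\xi_{(i,+)}$.

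By the law of large numbers, the type of the labelling converges in probability to the law of $\xi$. The entropy of the labelling is $N\sum_i\operatorname{Ent}(\xi_i\mid X)+o(N)$. Hence (G4) gives
$$\sum_i\operatorname{Ent}(\xi_i\mid X)\le\operatorname{Ent}\xi-\sum_i\operatorname{Ent}\xi_i .$$
Since $\operatorname{Ent}(\xi\mid X)=2\sum_i\operatorname{Ent}(\xi_i\mid X)$, this says that $I(X;\xi)\ge\sum_iI(p_iX;\xi_i)$. By (1), observing all the vectors $\sqrt t\,\pi_hX+Z_h$ is equivalent to observing $X$ with precision $t$. So $2I(X;\xi)\le\Phi_X(t)$. Refining the partitions proves (7).

**Step 2: a reverse inequality.** Applying $\pi_h$ to an observation of $X$ with precision $t$ gives an observation of $\pi_hX$ with precision $t\Gamma_h^{-1}$. Thus, for $h=(i,\pm)$,
$$\delta_h(t):=\operatorname{Tr}m_{Y_i}(t\Gamma_h^{-1})-\operatorname{Tr}\pi_hm_X(t)\pi_h^*\ \ge0 .$$
By (1) and (6),
$$\Phi_X(T)+\sum_h\int_0^T\delta_h=\sum_h\int_0^T\operatorname{Tr}m_{Y_i}(t\Gamma_h^{-1})\,dt. \tag{8}$$

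Fix $i$, and write $m=m_{Y_i}$, $\Gamma=\Gamma_{(i,+)}$ and $\Gamma'=I-\Gamma$. For $\theta\in(0,1)$ outside the spectrum of $\Gamma$, put
$$\Pi_\theta=1_{\{\Gamma>\theta\}},\qquad\Pi_\theta'=I-\Pi_\theta,\qquad S_\theta=\theta\Gamma^{-1}\Pi_\theta+(1-\theta)\Gamma'^{-1}\Pi_\theta' .$$
Then $S_\theta\le\theta\Gamma^{-1}$, and the difference has range $\ker\Pi_\theta$. Likewise $S_\theta\le(1-\theta)\Gamma'^{-1}$. Define
$$\epsilon_{i,\theta}(t)=\operatorname{Tr}S_\theta\Pi_\theta\big[m(tS_\theta)-m(t\theta\Gamma^{-1})\big]\ge0 .$$
We have $\int_0^1\Gamma^{-1}\Pi_\theta\,d\theta=\int_0^1\Gamma'^{-1}\Pi_\theta'\,d\theta=I$. Inserting these identities and rescaling $t$ gives
$$\int_0^T\operatorname{Tr}m(t\Gamma^{-1})\,dt=\int_0^1\!\int_0^{T/\theta}\big[\operatorname{Tr}S_\theta\Pi_\theta\, m(tS_\theta)-\epsilon_{i,\theta}(t)\big]\,dt\,d\theta,$$
$$\int_0^T\operatorname{Tr}m(t\Gamma'^{-1})\,dt\le\int_0^1\!\int_0^{T/(1-\theta)}\operatorname{Tr}S_\theta\Pi_\theta'\,m(tS_\theta)\,dt\,d\theta .$$
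Extend both trace integrals to $T_\theta=T/\min(\theta,1-\theta)$. By (6), their sum is then $\Phi_{Y_i}(T_\theta S_\theta)$. This is at most $\Phi_{Y_i}(AT)$, where $A=\max_h\|\Gamma_h^{-1}\|$. Combining this with (7) and (8) yields
$$\sum_h\int_0^T\delta_h+\sum_i\int_0^1\!\int_0^T\epsilon_{i,\theta}\,dt\,d\theta\ \le\ \sum_i\int_T^{AT}\operatorname{Tr}m_{Y_i}(t)\,dt\ \le\ C. \tag{9}$$

**Step 3: the tangent spaces respect the ports.** Let $P_h=\pi_h^*\Gamma_h^{-1}\pi_h$, the orthogonal projection on $(\ker\pi_h)^\perp$. An observation of $X$ with precision $t(I+P_h)/2$ still yields an observation of $\pi_hX$ with precision $t\Gamma_h^{-1}$. So Lemma 7(c) applies with $S=(I+P_h)/2$, $S'=I$ and $\epsilon\le C\delta_h$. By (9), $\mathcal T_X$ is $P_h$-invariant.

Similarly, (9) and Lemma 7(c) show that $\mathcal T_{Y_i}$ is $\Pi_\theta$-invariant for almost every $\theta$. Hence it is $\Gamma_h$-invariant.

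The rescaled error for $\pi_hX$ at precision $t\Gamma_h^{-1}$ differs from $\pi_h$ of the rescaled error for $X$ by a vector of mean square $t\delta_h(t)$. The former depends only on $\pi_hX$ and the noise. Therefore $\pi_hK^X_I(X)\pi_h^*=K^{Y_i}_{\Gamma_h^{-1}}(\pi_hX)$. It follows that
$$\pi_h\mathcal T_X(X)=\mathcal T_{Y_i}(\pi_hX),\qquad \pi_h^*\mathcal T_{Y_i}(\pi_hX)=P_h\mathcal T_X(X)\subset\mathcal T_X(X). \tag{10}$$

**Step 4: the tangent spaces are constant.** Let $Q_g$ and $Q_{g,h}$ be the orthogonal projections on $\mathcal T_X(X_g)$ and $\mathcal T_{Y_i}(\pi_hX_g)$. The projection $Q_{g,h}$ is the same at both ends of an edge, and it commutes with $\Gamma_h$. By (10), $\pi_hQ_g=Q_{g,h}\pi_h$. So $Q_g=\sum_{h'}\pi_{h'}^*Q_{g,h'}\pi_{h'}$, and
$$Q_{g,h}(\Gamma_h-\Gamma_h^2)=\sum_{h'\ne h}\pi_h\pi_{h'}^*Q_{g,h'}\pi_{h'}\pi_h^* .$$
Let $\Pi^\gamma$ be the eigenprojection of $\Gamma_h$ for the eigenvalue $\gamma$, and define positive maps
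$$\mathcal K_{hh'}(B)=\sum_\gamma\frac{\Pi^\gamma\pi_h\pi_{h'}^*B\,\pi_{h'}\pi_h^*\Pi^\gamma}{\gamma(1-\gamma)} .$$
Then $Q_{g,h}=\sum_{h'\ne h}\mathcal K_{hh'}(Q_{g,h'})$ and $\sum_{h'\ne h}\mathcal K_{hh'}(I)=I$. Iterating from the root $o$ gives
$$Q_{o,h}=\sum_\omega\mathcal K_\omega(Q_{g(\omega),h(\omega)}),\qquad\sum_\omega\mathcal K_\omega(I)=I. \tag{11}$$
Here $\omega$ ranges over the itineraries of length $\ell$ with $h_1=h$, and $\mathcal K_\omega=\mathcal K_{h_1h_1'}\circ\dots\circ\mathcal K_{h_\ell h_\ell'}$. The endpoints $g(\omega)$ are distinct words of length $\ell$.

We claim that $\|\mathcal K_\omega(I)\|<1$ when $\ell$ exceeds every strand length. Otherwise $\mathcal K_\omega(I)$ fixes a unit vector $y_1$. Since $\mathcal K_\omega(I)$ commutes with $\Gamma_{h_1}$, we may assume $\Gamma_{h_1}y_1=\gamma y_1$. Put
$$v_1=\pi_{h_1}^*y_1,\qquad y_2=\pi_{h_1'}v_1/\sqrt{\gamma(1-\gamma)} .$$
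Then $\langle y_2,\mathcal K_{\omega'}(I)y_2\rangle=1$, where $\omega'$ is the rest of $\omega$. On the other hand, $\sum_{h'\ne h_1}|\pi_{h'}v_1|^2=\gamma(1-\gamma)$. So $|y_2|=1$, and all ports other than $h_1,h_1'$ vanish on $v_1$.

By (1), $\pi_{h_1'}^*\pi_{h_1'}v_1=(1-\gamma)v_1$. Thus $y_2$ is an eigenvector of $\Gamma_{h_2}$, and we can repeat the construction. After rescaling, the resulting vectors $v_j$ form a strand of length $\ell$. This contradiction proves the claim.

On symmetric matrices, $\|\mathcal K_\omega\|=\|\mathcal K_\omega(I)\|$. By submultiplicativity, $\max_\omega\|\mathcal K_\omega\|\le Ce^{-c\ell}$. Taking traces in (11) gives $\sum_\omega\|\mathcal K_\omega\|\le C$. Hence $\sum_\omega\|\mathcal K_\omega\|^2\le Ce^{-c\ell}$.

If $\mathbb Ef(X)=0$, then (G3) and Haagerup's inequality give
$$\sum_{|g|=\ell}|\mathbb Ef(X_o)f'(X_g)|^2\le(\ell+1)^2\|f\|_2^2\|f'\|_2^2 .$$
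This holds first for bounded continuous $f,f'$, by passing to the limit, and then on $L^2$ by density. Now (11) and Cauchy–Schwarz give $\|\mathbb Ef(X_o)Q_{o,h}\|\le C(\ell+1)e^{-c\ell/2}\|f\|_2$ for every $\ell$. So each $Q_{o,h}$ is almost surely constant. Hence $\mathcal T_X(X)$ is a constant real subspace $\mathcal T$.

**Step 5: if $\mathcal T=0$, then $X=0$.** In this case $\operatorname{LIM}t\operatorname{Tr}m_X(t)=0$, and the same holds for each $Y_i$. The middle term of (9) then has lower limit zero. So all $\delta_h$ and $\epsilon_{i,\theta}$ vanish almost everywhere. By Lemma 7(c), $P_hX$ is independent of $(I-P_h)X$, and $\Pi_\theta Y_i$ is independent of $\Pi_\theta'Y_i$.

Let $\tilde X$ be the difference of two independent copies of $X$, and let $V_0$ be the real span of its support. Define $\tilde Y_i$ in the same way. Say that an idempotent $P$ on $V_0$ *splits* $\tilde X$ if $P\tilde X$ and $(I-P)\tilde X$ are independent. Each $P_h$ preserves $V_0$ and splits $\tilde X$, since the two parts are independent and symmetric. Likewise each $\Pi_\theta$ splits $\tilde Y_i$.

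Splitting idempotents commute, by the following argument of Darmois–Skitovich type. Let $\psi$ be the logarithm of the characteristic function of $\tilde X$ near zero. Put $\Psi(a,b,c)=\partial_a\partial_b\partial_c\psi$, as a distribution. If $P$ is the transpose of a splitting idempotent, then $\Psi(Pa,b,c)=\Psi(a,Pb,c)$. For two such maps,
$$\Psi(PP'a,b,c)=\Psi(a,Pb,P'c)=\Psi(P'Pa,b,c).$$
So $\partial_u\psi$ is affine for each $u$ in the range of $PP'-P'P$. If $u\ne0$, then $\langle u,\tilde X\rangle$ is a nondegenerate Gaussian. Data processing then gives $\Phi_X(T)\ge c\log T$ for large $T$. By (6), this contradicts $\operatorname{LIM}t\operatorname{Tr}m_X(t)=0$.

A product of commuting splitting idempotents splits, as one sees by factoring the characteristic function. So the splitting idempotents form a finite Boolean algebra. Call the ranges of its atoms the *factors* of $\tilde X$. Each factor lies in $\ker\pi_h$ or in $\operatorname{ran}P_h$. Since $\pi_h$ is injective on $\operatorname{ran}P_h$, it maps the factors of the second kind bijectively onto the factors of $\tilde Y_i$. Each factor of $\tilde Y_i$ lies in an eigenspace of $\Gamma_h$, because all the $\Pi_\theta$ split.

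Form a finite graph whose nodes are the factors of $\tilde X$ and whose edges are the factors of the $\tilde Y_i$. An edge joins its preimages under $p_i$ and $q_i$. Give a half-edge at port $h$ the corresponding eigenvalue of $\Gamma_h$ as its weight. This weight lies in $(0,1)$, and $\pi_h^*\pi_h$ acts on the node by that scalar.

By (1), the weights sum to one at each node and on each edge. So there are as many nodes as edges, and every degree is at least two. Hence every degree equals two. A cycle in this graph would give arbitrarily long strands, so the graph is empty. Thus $X$ is constant. Since $p-q$ is invertible, $X=0$.

**Step 6: conclusion.** We use induction on $\dim V$. Suppose alternative 2 fails. Choose an irreducible complex variety $\Xi\subsetneq V$ of minimal dimension with $\mathbb P(X\in\Xi)>0$. If $\mathcal T=0$, Step 5 gives alternative 1.

Otherwise, let $W\ne0$ be the complex span of $\mathcal T$. Let $f$ vanish on $\Xi$ and let $w\in W$. By Lemma 7(b), $\partial_wf(X)=0$ almost surely on $\{X\in\Xi\}$. By minimality, $\partial_wf$ vanishes on $\Xi$. Iterating and using Taylor's formula gives $\Xi+W=\Xi$.

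By (10), $M$ is the orthogonal direct sum of two networks with vertex spaces $W$ and $W^\perp$. Both satisfy the hypotheses of the theorem. The projection of $X$ on $W^\perp$ lies in the proper subvariety $\Xi\cap W^\perp$ with positive probability. By induction, that projection satisfies alternative 1. Hence so does $X$. ∎

## 6. Switching

We now prove Proposition 3 when $M$ and $M^\dagger$ are branching. Nonsingularity in size one says that $p-q$ is invertible, and likewise for $M^\dagger$. Put $G=D^{-1}$ and $G^\dagger=(D^\dagger)^{-1}$.

Fix $i$ with $\rho=\dim E_i>0$. For a pair $\alpha=(y,y')$ of distinct vertices, put $\delta_\alpha=\delta_y-\delta_{y'}$ and
$$J_\alpha e=e\otimes\delta_\alpha\quad(e\in E_i),\qquad L_\alpha=q_i\otimes\delta_\alpha^\top U_i,\qquad B(\beta,\alpha)=L_\beta GJ_\alpha .$$
Exchanging $\sigma_iy$ and $\sigma_iy'$ adds $J_\alpha L_\alpha$ to $D$. So switching two disjoint pairs $\alpha,\beta$ multiplies $\det D$ by
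$$R(\alpha,\beta)=\det\begin{pmatrix}I+B(\alpha,\alpha)&B(\alpha,\beta)\\B(\beta,\alpha)&I+B(\beta,\beta)\end{pmatrix}.$$
Choose $\varepsilon,\kappa$ for which Lemma 5 holds for both $M$ and $M^\dagger$, and put $C_0=2\rho\kappa+1$.

**Proposition 8.** *Along every typical sequence, all but a fraction $o(1)$ of the disjoint pairs $(\alpha,\beta)$ satisfy*
$$|R(\alpha,\beta)|\ge N^{-C_0}\|GJ_\alpha\|. \tag{12}$$

*Proof.* The norm of a polynomial will mean its supremum on the unit ball. For bounded degree and dimension, this norm is equivalent to the coefficient norm, and $\|fg\|\ge c\|f\|\|g\|$.

**Step 1: the off-diagonal blocks.** For $\beta=(w,w')$ disjoint from $\alpha$, write $v[\beta]=v(w)-v(w')$. The edge equations give
$$B(\beta,\alpha)e=p_i\,(GJ_\alpha e)[\beta].$$
For $e^*\in E_i^*$, let $u=G^\top L_\alpha^\top e^*$. The pair $(u,\,x^\top(u+e^*\otimes\delta_\alpha))$ lies in $V^\dagger\otimes\mathbb C^N$, and $D^\dagger$ maps it to $-e^*\otimes\delta_\alpha$. Hence, with $J_\alpha^\dagger e^*=e^*\otimes\delta_\alpha$,
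$$B(\alpha,\beta)^\top e^*=u_i[\beta]=-p_i^\dagger\,(G^\dagger J_\alpha^\dagger e^*)[\beta].$$

If $M\not\cong M^\dagger$, put $\mathcal Y=\operatorname{Hom}(E_i,V)\oplus\operatorname{Hom}(E_i^*,V^\dagger)$ and
$$Y=\big((GJ_\alpha)[\beta],\ (G^\dagger J_\alpha^\dagger)[\beta]\big)\in\mathcal Y .$$
If there is an isomorphism $\varphi:M^\dagger\to M$, then $G^\dagger J^\dagger_\alpha=\varphi^{-1}GJ_\alpha\varphi$. In that case we omit the dual summand, here and below. In both cases
$$B(\beta,\alpha)=\ell_1(Y),\qquad B(\alpha,\beta)=\ell_2(Y),$$
where $\ell_1,\ell_2:\mathcal Y\to\operatorname{End}E_i$ are linear surjections that do not depend on $N$.

Let $F=\det\ell_1\cdot\det\ell_2$, a nonzero form of degree $2\rho$ on $\mathcal Y$. If $\partial_bF=0$, then both factors are constant in the direction $b$, because degrees add. Since $\ell_1$ is onto, this forces $\ell_1b=0$. By linearity in $b$,
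$$\|\partial_bF\|\ge c|\ell_1b|\qquad(b\in\mathcal Y). \tag{13}$$

**Step 2: normalization.** Suppose that (12) fails for a fraction at least $c_0>0$ of the pairs along a subsequence. Let $m=\binom{2\rho}\rho$. By Jensen's inequality and (G1), we can choose $\alpha_1,\dots,\alpha_m$ with two properties:

* their $2m$ edges of type $i$ are separated as in Lemma 5;
* for a fraction at least $c_0^m/2$ of the $\beta$, called *bad*, (12) fails for every $(\alpha_k,\beta)$.

Let $\mathcal S=\bigoplus_kGJ_{\alpha_k}E_i$. For $v\in\mathcal S$, let $\nu(v)$ be the least $s$ such that $|v|\le s$ outside at most $\varepsilon N$ vertices. Lemma 5 gives
$$\#\{|v|>s\nu(v)\}\le CNs^{-1/\kappa}+C,\qquad \max|v|\le CN^\kappa\nu(v). \tag{14}$$
Thus $\nu$ is homogeneous and positive definite, and $\nu(v+v')\le C(\nu(v)+\nu(v'))$ for large $N$. By Carathéodory's theorem, $\nu$ is uniformly bounded on the convex hull of its unit ball. By John's theorem, it is therefore equivalent to a Hermitian norm on $\mathcal S$, with constants independent of $N$. Give $\mathcal S$ this norm, and treat $\mathcal S^\dagger=\bigoplus_kG^\dagger J^\dagger_{\alpha_k}E_i^*$ in the same way.

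Put $\mathbf V=\operatorname{Hom}(\mathcal S,V)\oplus\operatorname{Hom}(\mathcal S^\dagger,V^\dagger)$, and let $\mathbf v(y)\in\mathbf V$ be evaluation at $y$. In orthonormal bases, $\mathbf v$ solves the equations of a fixed direct sum of copies of $M$ and $M^\dagger$, outside $2m$ edges. By (14), along a subsequence its empirical law converges to that of a vector $X$ with a finite moment of positive order.

Every unit vector of $\mathcal S$ or $\mathcal S^\dagger$ has size at least $c$ at $\varepsilon N$ vertices. So no nontrivial linear combination of the $M$-components of $X$ vanishes almost surely, and likewise for the $M^\dagger$-components. By (S), alternative 1 of Theorem 6 fails. Alternative 2 therefore holds for $X$, and also for the difference $X-X'$ of two independent copies.

For uniform $\beta$, the vector $\xi_\beta=\mathbf v[\beta]$ converges in law to $X-X'$. Hence, by compactness:

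**(A)** If $Q_N$ are nonzero polynomials of bounded degree on $\mathbf V$ and $\eta_N\to0$, then the fraction of $\beta$ with $|Q_N(\xi_\beta)|\le\eta_N\|Q_N\|$ tends to zero.

**Step 3: a large coefficient.** Define $Y_k:\mathbf V\to\mathcal Y$ by composition with $GJ_{\alpha_k}$ and $G^\dagger J^\dagger_{\alpha_k}$. Then $Y_k\xi_\beta$ is the vector $Y$ of Step 1 for $(\alpha_k,\beta)$. Put $\mathbf V_k=\bigcap_{l\ne k}\ker Y_l$ and $g_k=\|GJ_{\alpha_k}\|$.

If $v=\sum_lGJ_{\alpha_l}e_l$, then $|e_k|\le2\max|v|\le CN^\kappa\nu(v)$, and the same holds in $\mathcal S^\dagger$. So $Y_k:\mathbf V_k\to\mathcal Y$ has a right inverse of norm at most $CN^\kappa$. Also, (14) gives $\|\ell_1Y_k\|\ge cN^{-\kappa-1/2}g_k$.

For a polynomial $f$ on $\mathbf V=\mathbf V_k\oplus\mathbf V_k^\perp$, let $f^{[k]}$ be the sum of its terms of degree at least $2\rho-1$ in the $\mathbf V_k$ coordinates. Let $f_k=F\circ Y_k$. It is homogeneous of degree $2\rho$, so $f_k$ and $f_k^{[k]}$ have the same gradient on $\mathbf V_k$. For $\xi\in\mathbf V_k$ and $\zeta\in\mathbf V$, this gives
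$$\partial_\zeta f_k^{[k]}(\xi)=(\partial_{Y_k\zeta}F)(Y_k\xi).$$
Maximize over unit vectors $\xi,\zeta$ and use (13). We obtain
$$\|f_k^{[k]}\|\ge cN^{-2\rho\kappa-1/2}g_k. \tag{15}$$

**Step 4: eliminating the diagonal block.** We have no control of $I+B(\beta,\beta)$, so we eliminate it. Expand $R(\alpha_k,\beta)$ in the $m$ minors $\Delta_0=1,\Delta_1,\dots,\Delta_{m-1}$ of this block:
$$R(\alpha_k,\beta)/g_k=\sum_{l=0}^{m-1}r_{kl}(\xi_\beta)\,\Delta_l(\beta). \tag{16}$$
Each $r_{kl}$ is a polynomial in $Y_k\xi$ whose coefficients do not depend on $\beta$. We have $r_{k0}=\pm f_k/g_k$, and $\deg r_{kl}\le2\rho-2$ for $l\ge1$.

Let $j\le m-1$ be the rank of the $m\times(m-1)$ matrix $(r_{kl})_{l\ge1}$ over the field of rational functions. Choose a $j\times j$ minor $Q_0$ of this matrix with maximal norm, taking $Q_0=1$ if $j=0$. Add an unused row $k$ and the column $0$, and call the resulting minor $Q$.

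Rows other than $k$ do not involve the $\mathbf V_k$ coordinates. Therefore $Q^{[k]}=\pm Q_0f_k^{[k]}/g_k$, and (15) gives
$$\|Q\|\ge cN^{-2\rho\kappa-1/2}\|Q_0\|.$$
All minors of size $j+1$ that avoid column $0$ vanish identically. So we can replace column $0$ by the sums (16) without changing $Q(\xi_\beta)$. For bad $\beta$, these sums have modulus below $N^{-C_0}$. Expanding along this column and using the maximality of $Q_0$ gives
$$|Q(\xi_\beta)|\le CN^{-C_0}\|Q_0\|(1+|\xi_\beta|)^{2\rho m}\le CN^{-1/2}\|Q\|(1+|\xi_\beta|)^{2\rho m}.$$
Since $\xi_\beta$ is tight, this contradicts (A). ∎

*Proof of Proposition 3 in the branching case.* Choose the permutations and the disjoint pairs $\alpha,\beta$ uniformly and independently. Proposition 8 applies to every sequence from the sets $\Omega_N$, so (12) holds whp. Since $\|GJ_\alpha\|\ge c$, we have $|R|\ge cN^{-C_0}$ whp.

Switching $\alpha$ and $\beta$ is a measure-preserving involution that replaces $R$ by $1/R$. Hence $|R|\le CN^{C_0}$ whp, and (12) gives $\|GJ_\alpha\|\le CN^{2C_0}$ whp. So there is $C_1$ such that whp, for every $i$, we have $\|GJ_\alpha\|\le N^{C_1}$ for all but $o(N^2)$ pairs $\alpha$.

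Take a unit vector $u$ with $\|D^\top u\|=s:=1/\|G\|$. For these pairs,
$$|u_i[\alpha]|=|(GJ_\alpha)^\top D^\top u|\le sN^{C_1}.$$
So there is $u_0\in E^*$ such that $u$ and $x^\top u$ are within $CsN^{C_1}$ of $u_0$ at all but $o(N)$ vertices. Evaluating $D^\top u$ at such a vertex gives $|(p-q)^\top u_0|\le CsN^{C_1}$. Hence $|u_0|\le CsN^{C_1}$.

The vector $\tilde u$ of (3) is therefore at most $CsN^{C_1}$ outside $o(N)$ vertices, and $|D^\dagger\tilde u|\le Cs$ everywhere. Lemma 5, with no defects, gives $\max|\tilde u|\le CsN^{C_1+\kappa}$. Thus $1=\|u\|\le CsN^{C_1+\kappa+1/2}$. ∎

## 7. Networks with a Gaussian variable

Call a network *tall* if every subnetwork with $V'\ne0$ has $\chi<0$.

**Lemma 9.** *Let $M$ involve only permutation variables, and let $D_\infty$ be its operator on $\ell^2(F_d;V)$.*

*(a) If $M$ is tall, then $D_\infty$ is bounded below.*

*(b) The von Neumann dimension of $\ker D_\infty$ is at most the maximum of $\chi$ over subnetworks.*

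*Proof.* Suppose that $v_n$ are unit vectors with $D_\infty v_n\to0$. Along a subsequence, let $\Sigma=\lim\sum_gv_n(g)v_n(g)^*$. Write $\Sigma=\Sigma_o+\sum_h\Sigma_h$, where $\Sigma_o$ comes from the root and $\Sigma_h$ comes from the vertices whose port $h$ points towards the root.

Sum the outer products of the values on edges of type $i$ in three ways: at their tails, at their heads, and at their ends farther from the root. This gives
$$A_i:=p_i\Sigma p_i^*=q_i\Sigma q_i^*=\sum_{h=(i,\pm)}\pi_h\Sigma_h\pi_h^* .$$
So $\operatorname{ran}\Sigma\ne0$ and the spaces $\operatorname{ran}A_i$ form a subnetwork. Let $+$ denote the pseudoinverse. Since $\Sigma^{1/2}\pi_h^*A_i^+\pi_h\Sigma^{1/2}$ is a projection,
$$\sum_i\operatorname{rank}A_i=\sum_h\operatorname{Tr}\pi_h^*A_i^+\pi_h\Sigma_h\le\sum_h\operatorname{Tr}\Sigma^+\Sigma_h=\operatorname{rank}\Sigma-\operatorname{Tr}\Sigma^+\Sigma_o .$$
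Thus this subnetwork has $\chi\ge0$, which proves (a).

A nonzero kernel vector can be translated so that $\Sigma_o\ne0$, which gives $\chi>0$. This proves (b) when the maximum is zero. If the maximum is positive, the maximizing subnetworks are closed under intersection, because $\chi(M'+M'')+\chi(M'\cap M'')=\chi(M')+\chi(M'')$. So there is a least one, and it has $V'\ne0$. Replace $V$ by a hyperplane not containing $V'$. The maximum drops, and the kernel dimension drops by at most one. Induction proves (b). ∎

We now allow Gaussian variables again.

**Lemma 10.** *If $M$ is a tall subnetwork of a nonsingular network, then there is $c>0$ such that whp $\|Dv\|\ge c\|v\|$ for all $v$.*

*Proof.* For a unit vector $v$, the matrix $\Sigma(v)=\sum_yv(y)v(y)^*$ is positive with trace one. If it is close to a fixed $\Sigma$ with range $W$, then $v$ is close to a unit vector $v'\in W\otimes\mathbb C^N$ with $\Sigma(v')\ge\eta I_W$. Here $\eta$ is half the least positive eigenvalue of $\Sigma$.

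By compactness, it suffices to fix $W\ne0$ and $\eta>0$, and to find $\varepsilon>0$ such that whp no unit vector $v\in W\otimes\mathbb C^N$ with $\Sigma(v)\ge\eta I_W$ has $\|Dv\|\le\varepsilon$.

If $p_jW\not\subset q_jW$ for a Gaussian index $j$, this follows by applying a functional that kills $q_jW$ but not $p_jW$. So assume $p_jW\subset q_jW$ for all Gaussian $j$, and put $k=\sum_j\dim q_jW$, summed over these indices. Let $D_0$ consist of the permutation rows of $D$, restricted to $W\otimes\mathbb C^N$.

If $k=0$, the network of $D_0$ is tall. By Lemma 9(a) and [BC], whp $D_0$ is bounded below on $W\otimes\mathbf 1^\perp$. It is bounded below on $W\otimes\mathbf 1$ by nonsingularity. It respects this orthogonal decomposition, so we are done.

If $k\ge1$, tallness shows that every subnetwork of the network of $D_0$ has $\chi\le k-1$. By Lemma 9(b) and convergence of moments, there is $\delta>0$ such that whp $D_0$ has at most $(k-\frac12)N$ singular values in $[0,\delta]$. Condition on such permutations. The set of our vectors $v$ with $\|D_0v\|\le\varepsilon$ then contains a $C\varepsilon$-net of itself with at most $(C/\varepsilon)^{(2k-1)N}$ points, where $C$ does not depend on $\varepsilon$.

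Fix a net point $v$. For a Gaussian index $j$, view $q_jv$ as an $N\times k_j$ matrix $Y$, where $k_j=\dim q_jW$. Then $Y^*Y\ge cI$. The component of $x_jY$ orthogonal to the columns of $Y$ has the law of $Z(Y^*Y)^{1/2}$, where $Z$ is an $(N-k_j)\times k_j$ matrix of independent complex Gaussians of variance $1/N$. Hence the Gaussian rows of $Dv$ have norm at most $C\varepsilon$ with probability at most $(C'\varepsilon)^{2k(N-\dim V)}$. For small $\varepsilon$, the union bound tends to zero. ∎

*Proof of Proposition 3 when $\rho=\dim E_j>0$ for a Gaussian index $j$.* As a function of one real coordinate $t$ of $x_j$, the determinant of $D$ is almost surely a nonzero polynomial of degree at most $2\dim V$. Its logarithmic derivative is at most $C$ divided by the distance from $t$ to its roots. The density of $t$ is at most $C\sqrt N$. So the logarithmic derivative exceeds $N^3$ with probability $O(N^{-5/2})$.

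Take a union bound over the $N^2$ coordinates. Hermitian matrices span all matrices over $\mathbb C$, so Jacobi's formula gives, whp,
$$\big|\operatorname{Tr}\big(G\,(q_j\otimes\delta_y\delta_{y'}^\top)\big)\big|\le CN^3\qquad\text{for all }y,y', \tag{17}$$
where $G=D^{-1}$.

Fix $y$, and let $v(y')\in\operatorname{Hom}(E_j,V)$ be the map $e\mapsto G(e\otimes\delta_y)(y')$. This is a vector for the network $M\otimes E_j^*$, and its image under that network's operator has bounded norm. By (17), the functional $\ell(\xi)=\operatorname{Tr}(q_j\xi)$ is at most $CN^3$ on every $v(y')$.

Since $q_j$ is onto, $\ker\ell$ contains no space $V\otimes L$ with $0\ne L\subset E_j^*$. By (S), the subnetwork with vertex space $\ker\ell$ and full edge spaces is tall. Apply Lemma 10 to the pointwise projection of $v$ on $\ker\ell$. This gives $\|v\|\le CN^{7/2}$, simultaneously for all $y$. Thus $G$ has norm at most $CN^4$ on $E_j\otimes\mathbb C^N$. Equivalently,
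$$\|u_j\|\le CN^4\|D^\top u\|\qquad\text{for all }u\in E^*\otimes\mathbb C^N .$$

The space $V_0=\{(u,u')\in V^\dagger:u_j=0\}$ is a proper subspace of $V^\dagger$. With full edge spaces it defines a tall subnetwork, since $M^\dagger$ is stable. By (3), $(u,x^\top u)$ lies within $CN^4\|D^\top u\|$ of a vector $w\in V_0\otimes\mathbb C^N$ with $\|D^\dagger w\|\le CN^4\|D^\top u\|$. Lemma 10 gives $\|u\|\le CN^4\|D^\top u\|$. ∎

This completes the proofs of Proposition 3 and Theorem 2(a).

## 8. Proof of Theorems 2(b) and 1

Let $B_N=|A_N-z|^2$ and $B=|a(u,s)-z|^2$, and let $\operatorname{tr}$ denote the normalized matrix trace. Let $L$ bound the length of the words in $B_N$, and put $\Theta=\max(1,\max_j\|H_j\|/3)$. Choose $K$ with $\|B\|\le K$ and $\|B_N\|\le K\Theta^L$. The standard GUE norm bound gives $\mathbb P(\Theta>t)\le Ce^{-cNt^2}$ for $t\ge1$.

**Lemma 11.** *Let $h$ be a polynomial of degree at most $n$, where $n\ge1$, with $|h|\le1$ on $[0,K]$. For $N\ge Cn^2$,*
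$$|\mathbb E\operatorname{tr}h(B_N)-\tau h(B)|\le Cn^4/N .$$

*Proof.* Chebyshev's extremal bound gives $|h(t)|\le(4t/K)^n$ for $t\ge K$. So for $N\ge Cn$,
$$\mathbb E\big[\|h(B_N)\|\,1_{\{\Theta>1\}}\big]\le Ce^{-cN},\qquad|\mathbb E\operatorname{tr}h(B_N)|\le C. \tag{18}$$

Apply Wick's formula as in [Ne, Lemma 3.2]. The Gaussian expectation of the trace of a word of length at most $Ln$ is a sum of terms $N^{-k}\prod_w\operatorname{Fix}w(U)$, where $\operatorname{Fix}$ counts fixed points. Here $k$ and the number of factors are $O(n)$, and the words $w$ have total length at most $Ln$.

Classify the tuples of closed paths counted by this product according to their coincidences. A consistent pattern with $v$ vertices and $e_i$ edges of type $i$ contributes $(N)_v/\prod_i(N)_{e_i}$ to the expectation, where $(N)_v$ is a falling factorial. Therefore, for $N\ge Cn$,
$$\mathbb E\operatorname{tr}h(B_N)=\frac{f(1/N)}{g(1/N)},\qquad g(t)=\prod_{j\le Ln}(1-jt)^d,$$
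where $f$ is a Laurent polynomial of degree $O(n)$. By [Ne], the left side converges to $\tau h(B)$. So $f$ is a polynomial, and $f(0)=\tau h(B)$.

Let $N_0=C'n^2$ for a large integer $C'$. On $[0,1/N_0]$ we have $\frac12\le g\le1$ and $|g'|\le Cn^2$. By (18), $|f|\le C$ at the points $1/N$ with $N\ge N_0$, and these points are $N_0^{-2}$-dense in the interval. Markov's polynomial inequality gives $\|f'\|_\infty\le2(\deg f)^2N_0\|f\|_\infty$ there. Hence $\|f\|_\infty\le C+\frac12\|f\|_\infty$, and then $\|(f/g)'\|_\infty\le Cn^4$. ∎

Fix $z\notin\mathcal N_a$. By [Ne], the spectral distribution of $B_N$ converges weakly in probability to that of $B$. Also $\|B_N\|\le K$ whp. If $\tau\log B=-\infty$, this already proves Theorem 2(b).

Otherwise, fix $0<\delta<1$ and put
$$f_N(t)=\log_+\frac{\delta}{\max(t,N^{-1/10})}.$$
This function is bounded by $\log N$ and has Lipschitz constant at most $N^{1/10}$. By Jackson's theorem, a polynomial of degree $\lfloor N^{1/5}\rfloor$ approximates it on $[0,K]$ within $CN^{-1/10}$. Lemma 11 and (18) give
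$$\mathbb E\operatorname{tr}f_N(B_N)\le\tau\log_+(\delta/B)+o(1).$$

By Theorem 2(a), $B_N\ge N^{-2C}$ whp. For large $N$ and $N^{-2C}\le t\le\delta^2$, we have $\log(1/t)\le\max(2,40C)f_N(t)$. Moreover, $\tau\log_+(\delta/B)\to0$ as $\delta\to0$. So the logarithm is uniformly integrable, in probability, for the spectral distributions of $B_N$. This proves Theorem 2(b).

Finally, we use Girko's hermitization lemma [BCh, Lemma 4.3]. Its hypotheses are that, for almost every $z$, the singular value distribution of $A_N-z$ converges in probability and the logarithm is uniformly integrable in probability. Its conclusion is that the eigenvalue distribution converges in probability to the measure with the limiting logarithmic potential. We have verified the hypotheses outside the null set $\mathcal N_a$, and the limiting potential is that of $\mu_a$. This proves Theorem 1. ∎

## References

[AD] A. Adhikari, A. Dembo, *Spectral measure for uniform d-regular digraphs*, arXiv preprint (2023).

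[BC] C. Bordenave, B. Collins, *Eigenvalues of random lifts and polynomials of random permutation matrices*, Ann. of Math. 190 (2019).

[BCh] C. Bordenave, D. Chafaï, *Around the circular law*, Probab. Surveys 9 (2012).

[BCZ] A. Basak, N. Cook, O. Zeitouni, *Circular law for the sum of random permutation matrices*, Electron. J. Probab. 23 (2018).

[Bo] L. Bowen, *The ergodic theory of free group actions: entropy and the f-invariant*, Groups Geom. Dyn. 4 (2010).

[BS] Á. Backhausz, B. Szegedy, *On the almost eigenvectors of random regular graphs*, Ann. Probab. 47 (2019).

[CGH] N. Cook, A. Guionnet, J. Husson, *Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices*, Ann. Inst. H. Poincaré Probab. Statist. 58 (2022).

[CGTV] C.-F. Chen, J. Garza-Vargas, J. Tropp, R. van Handel, *A new approach to strong convergence*, arXiv:2405.16026.

[CKMYZ] B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan, P. Zhong, *Brown measures and spectral convergence for arbitrary GUE polynomials*, arXiv:2611.12785.

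[GSV] D. Guo, S. Shamai, S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005).

[H1] Y. Han, *Brown measure convergence for the spectrum of polynomials in Ginibre matrices*, arXiv:2606.01664.

[H2] Y. Han, *Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints*, arXiv:2611.20657.

[Ha] U. Haagerup, *An example of a non nuclear C\*-algebra, which has the metric approximation property*, Invent. Math. 50 (1979).

[HH] Y. He, J. Huang, *The oriented Kesten–McKay law for random regular digraphs*, arXiv:2609.05297.

[K] A. King, *Moduli of representations of finite dimensional algebras*, Quart. J. Math. 45 (1994).

[Ne] M. Neagu, *Asymptotic freeness of random permutation matrices from Gaussian matrices*, arXiv:math/0410028.

[Ni] A. Nica, *Asymptotically free families of random unitaries in symmetric groups*, Pacific J. Math. 157 (1993).
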